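# Failure of the Gidas–Spruck theorem in every non-flat periodic medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the Liouville theorem for the subcritical Lane–Emden equation survives in a periodic medium of dimension $n\ge3$. We prove that it holds on the universal cover of a closed aspherical manifold if and only if the manifold is flat. It holds for a periodic Schrödinger operator at the bottom of its spectrum if and only if the potential is constant. The exponents for which it holds on all tori, or for all periodic potentials, are exactly those up to the Serrin exponent. At the Sobolev exponent, we obtain ground states at and slightly below the bottom of the spectrum for every non-constant periodic potential, dimension three included.

## 1. Introduction

The Liouville theorem of Gidas and Spruck [14] is one of the basic tools of superlinear elliptic theory. Let $n\geq3$, and denote the Serrin and Sobolev exponents by
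$$2_*:=\frac{2(n-1)}{n-2},\qquad 2^*:=\frac{2n}{n-2}.$$
The theorem states that, for $2<p<2^*$, the equation
$$-\Delta u=u^{p-1}\tag{1.1}$$
has no positive solution on $\mathbb R^n$, nor on any complete $n$-manifold with non-negative Ricci curvature. For $p\le2_*$, Euclidean volume growth alone is enough [15]. Between $2_*$ and $2^*$, the known proofs rely on curvature or on symmetry.

A periodic medium has neither, but it looks Euclidean at small scales and, by homogenization, at large ones. One may therefore expect the theorem to persist. For the lattice $\mathbb Z^n$ this was conjectured by Hua and Li [19]. Recently, He and Ji [18] found a positive solution on $\mathbb Z^n$ at $p=2^*$. Garay and Novoa [13] then disproved the conjecture, showing that solutions exist slightly below $2^*$ and do not exist slightly above $2_*$.

In this paper we settle the question for continuous media, where, to our knowledge, it was open. We consider (1.1) on the universal cover of a closed manifold, as well as the stationary Schrödinger equation
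$$-\Delta u+Vu=\lambda u+u^{p-1}\qquad\text{on }\mathbb R^n.\tag{1.2}$$
Here $V$ is smooth and $\mathbb Z^n$-periodic, and $\lambda_0$ will denote the bottom of the spectrum of $-\Delta+V$. If $V$ is constant and $\lambda=\lambda_0$, then (1.2) reduces to (1.1). Liouville-type statements for (1.2) also serve as a compactness tool in the search for solutions of prescribed mass [17].

Recall that a closed connected manifold is *aspherical* if its universal cover is contractible. Tori are the main example.

**Theorem 1.1.** *Let $M$ be a closed aspherical Riemannian manifold of dimension $n\ge3$. If $M$ is not flat, there is $\varepsilon>0$ such that, for every $p\in(2^*-\varepsilon,2^*)$, equation (1.1) has a positive solution with finite Dirichlet energy on the universal cover of $M$. Hence the Gidas–Spruck theorem holds on the universal cover if and only if $M$ is flat.*

**Theorem 1.2.** *Let $n\ge 3$, let $V$ be non-constant and let $\lambda=\lambda_0$. There is $\varepsilon>0$ such that (1.2) has a positive solution $u\in L^{2^*}(\mathbb R^n)$ for every $p\in(2^*-\varepsilon,2^*)$. If $n\geq5$, one can take $u\in H^1(\mathbb R^n)$.*

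No lower bound on the size of the inhomogeneity is required. The interval of exponents depends on the medium, and it can fill almost all of $(2_*,2^*)$.

**Theorem 1.3.** *For every $p_1\in(2_*,2^*)$, there are a conformally flat $n$-torus and a periodic potential $V$ for which (1.1) on the universal cover, and (1.2) with $\lambda=\lambda_0$, have positive solutions for all $p\in[p_1,2^*)$. For $2<p\le2_*$, no torus and no periodic potential admits one.*

We then turn to $p=2^*$. For $\lambda\le\lambda_0$ set
$$S(\lambda):=\inf_{0\neq u\in C_c^\infty(\mathbb R^n)}\frac{\int_{\mathbb R^n}|\nabla u|^2+(V-\lambda)u^2\,dx}{\|u\|_{2^*}^2}.$$
A *ground state* is a minimizer in the completion of $C_c^\infty$ with respect to the numerator.

**Theorem 1.4.** *Let $n\geq3$ and let $V$ be non-constant. There is $\lambda_*\in[\min V,\lambda_0)$ such that ground states exist for $\lambda\in(\lambda_*,\lambda_0]$ and do not exist for $\lambda<\lambda_*$. In particular, (1.2) with $p=2^*$ has a positive solution for every $\lambda\in(\lambda_*,\lambda_0]$.*

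For $n\ge4$ and $\lambda<\lambda_0$, this follows from the method of Brezis and Nirenberg [6], which gives $\lambda_*=\min V$. The new cases are $\lambda=\lambda_0$ and $n=3$. Chabrowski and Szulkin [7] treated the critical equation for $n\geq4$ and $\lambda$ in a spectral gap. Upper endpoints of spectral bands were studied in [3, 25].

Our strategy comes from Dovetta's analysis of the threshold mass on periodic metric graphs [11], which builds on [1]. There, an optimizing sequence for a functional inequality is centred by periodicity. If it vanished, it would obey the inequality with the constant of the real line. A strict gap with that constant, obtained for a model graph by laying the soliton along it, then gives compactness.

We apply this scheme to the Sobolev inequality, laying the Aubin–Talenti function on the manifold through harmonic coordinates. The gap turns out to be strict unless these coordinates are an isometry. A penalization then converts the gap into a subcritical solution. Unlike on the lattice, concentration at points is possible, so this last step has to work without a critical extremal (see Remark 3.1).

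Harmonic coordinates are classical in homogenization, see for instance [21]. The favourable sign in Proposition 3.2 is a nonlinear relative of the sign of the Burnett tensor [8], and (3.6) has a mass-critical analogue in [20]. We also use concentration-compactness [22] and Moser's test functions. We do not determine the full set of exponents admitting solutions in a given medium.

The paper is organised as follows. Section 2 introduces periodic manifolds. Section 3 deals with the critical exponent, and Section 4 with the subcritical regime. Appendix A collects the group theory needed for Theorem 1.1.

## 2. Periodic manifolds: formal definition

**Definition 2.1.** A *periodic manifold* is a connected $n$-manifold $N$ without boundary, equipped with a smooth metric $g$, a measure $\mu$ with smooth positive density, and an infinite group $\Gamma$. The group acts freely, properly discontinuously and cocompactly, and it preserves $g$ and $\mu$.

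We write $M=N/\Gamma$ and call $\Gamma$-invariant functions *periodic*. Integrals and norms on $N$ and $M$ refer to $\mu$. We set
$$D(u):=\int_N|\nabla u|^2,\qquad S_N:=\inf_{0\ne u\in C_c^\infty(N)}\frac{D(u)}{\|u\|_{2^*}^2},$$
and $-\Delta$ denotes the operator associated with $D$.

The Sobolev constant of $\mathbb R^n$ is denoted by $S_n$. By [2, 24], it is attained by $U(y)=c_n(1+|y|^2)^{-(n-2)/2}$, normalized so that
$$-\Delta U=U^{2^*-1},\qquad\int_{\mathbb R^n}|\nabla U|^2=\int_{\mathbb R^n} U^{2^*}=S_n^{n/2}.$$

**Remark 2.1.** Equation (1.2) fits this framework. Let $w>0$ be the periodic solution of $-\Delta w+Vw=\lambda_0w$. It is constant only if $V$ is. Let $N=\mathbb R^n$ carry the metric $g=w^{4/(n-2)}dx^2$ and its volume $\mu=w^{2^*}dx$. For $u=wv$,
$$\int_{\mathbb R^n}|\nabla u|^2+(V-\lambda)u^2\,dx=D(v)+(\lambda_0-\lambda)\int_Nw^{2-2^*}v^2,\qquad\int_{\mathbb R^n}|u|^{2^*}dx=\int_N|v|^{2^*}.\tag{2.1}$$
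For $\lambda=\lambda_0$, equation (1.2) becomes $-\Delta v=w^{p-2^*}v^{p-1}$ on $N$.

Fix a smooth bounded connected open set $\mathcal K\subset N$, the *cell*, whose translates $\mathcal K_\gamma=\gamma\mathcal K$ cover $N$. They have bounded overlap. For $1<r\le2^*$ let
$$\mathcal D_r:=\{u\in L^r(N):\nabla u\in L^2(N)\},\qquad\mathcal D:=\mathcal D_{2^*}.$$
Put $t=\max\{2,r\}$. Summing the Sobolev–Poincaré inequality over the cells gives
$$\sum_\gamma\|u\|^t_{L^{2^*}(\mathcal K_\gamma)}\le C(\|\nabla u\|_2+\|u\|_r)^t.\tag{2.2}$$
Consequently, for $t\le q\le2^*$,
$$\int_N|u|^q\le C\sup_\gamma\|u\|_{L^q(\mathcal K_\gamma)}^{q-t}\,(\|\nabla u\|_2+\|u\|_r)^t.\tag{2.3}$$
Thus $\mathcal D_r\subset L^q$ for $r\le q\le2^*$. Moreover, $C_c^\infty$ is dense in $\mathcal D_r$: replace $u$ by $\operatorname{sign}(u)(|u|-\eta)_+\in L^2$, then cut off and mollify.

For the rest of this section let $\Gamma=\mathbb Z^n$. Choose $\chi\in C_c^\infty(N)$ with $\sum_\gamma\chi(\gamma^{-1}x)=1$. The map $X_0(x)=\sum_\gamma\gamma\,\chi(\gamma^{-1}x)$ satisfies $X_0(\gamma x)=X_0(x)+\gamma$. Since $\Delta X_0$ is periodic with zero mean on $M$, subtracting a periodic map makes $X_0$ harmonic.

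No non-trivial linear combination of the components of this map is constant, so their Gram matrix over $M$ is positive definite. After a linear change of variables, we may identify $\Gamma$ with a lattice of $\mathbb R^n$ and obtain a proper map $X:N\to\mathbb R^n$ such that
$$\Delta X=0,\qquad X(\gamma x)=X(x)+\gamma,\qquad\int_M\sigma_{ij}=\mu(M)\delta_{ij},\qquad\sigma_{ij}:=\langle\nabla X_i,\nabla X_j\rangle.\tag{2.4}$$

Let $P$ be a fundamental parallelepiped of $\Gamma$, and let $\Gamma^*=\{k:k\cdot\gamma\in2\pi\mathbb Z\ \ \forall\gamma\in\Gamma\}$. We define
$$\theta:=\frac{\mu(M)}{|P|},\qquad S_\infty:=\theta^{2/n}S_n.$$
The number $S_\infty$ is the Sobolev constant of the homogenized medium.

**Definition 2.2.** $N$ is *Euclidean* if $\sigma_{ij}\equiv\delta_{ij}$ for all $i,j$.

In this case $X$ is a local isometry from a complete manifold to $\mathbb R^n$, hence an isometry.

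**Lemma 2.1.** *(i) Let $f$ be continuous and periodic. Let $h\in C^\infty(\mathbb R^n)$ and each of its derivatives be $O(|y|^{-n-1})$ at infinity. Then, as $\varepsilon\to0$,*
$$\varepsilon^n\int_Nf\,h(\varepsilon X)=\frac1{|P|}\int_Mf\int_{\mathbb R^n}h\,dy+O(\varepsilon^3).$$

*(ii) Let $0<\delta\le1$, and let the Fourier transform of $F\in L^2(\mathbb R^n)$ be supported in $\{|k|\le\delta\}$. Then, with $C$ independent of $F$ and $\delta$,*
$$\int_N|F(X)|^{2^*}\le(1+C\delta)\,\theta\int_{\mathbb R^n}|F|^{2^*}dy.$$

*Proof.* Both statements rest on the identity $\int_Nf\,h(X)=\int_Mf\sum_\gamma h(X+\gamma)$.

For (i), Poisson's formula gives
$$\varepsilon^n\sum_\gamma h(\varepsilon(y+\gamma))=|P|^{-1}\sum_{k\in\Gamma^*}\hat h(k/\varepsilon)e^{ik\cdot y},$$
and $\hat h$ decays faster than any power.

For (ii), write $F=F*\phi_\delta$, where $\phi_\delta=\delta^n\phi(\delta\,\cdot)$ and $\phi$ is a Schwartz function with $\hat\phi=1$ on the unit ball. For $z\in P$,
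$$|\phi_\delta(y)-\phi_\delta(y+z)|\le C\delta^{n+1}(1+\delta|y|)^{-n-1}.$$
By Schur's test, the sequence $\big(F(y+\gamma)-F(y+\gamma+z)\big)_\gamma$ has $\ell^{2^*}$ norm at most $C\delta\|F\|_{2^*}$. Taking the $L^{2^*}(P)$ norm in $z$ yields, for every $y$,
$$\Big(|P|\sum_\gamma|F(y+\gamma)|^{2^*}\Big)^{1/2^*}\le(1+C\delta)\|F\|_{2^*}.$$
It remains to put $y=X(x)$ and integrate over $M$. ∎

## 3. The critical regime $p=2^*$

Throughout this section $\Gamma=\mathbb Z^n$. We first show that functions which are small on every cell almost obey the homogenized Sobolev inequality. Set
$$\omega(u):=\sup_\gamma\|u\|_{L^{2^*}(\mathcal K_\gamma)}.$$

**Proposition 3.1.** *For every $\delta>0$ there is $C_\delta$ such that, for all $u\in\mathcal D$,*
$$\int_N|u|^{2^*}\le(1+\delta)\Big(\frac{D(u)}{S_\infty}\Big)^{2^*/2}+C_\delta\,\omega(u)^{2^*-2}D(u).\tag{3.1}$$
*In particular, $S_N>0$.*

*Proof.* We may assume that $u\in C_c^\infty(N)$ and that $\delta$ is small. It suffices to obtain $1+C\delta$ in place of $1+\delta$.

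Let $B$ be the closed Voronoi cell of $\Gamma^*$ at the origin, so that $|B|=(2\pi)^n/|P|$. For $k\in B$ define the periodic function
$$u_k(x):=\sum_\gamma u(\gamma x)e^{-ik\cdot X(\gamma x)}.$$
Fourier inversion and Parseval's identity on $\Gamma$ give
$$u=\frac1{|B|}\int_Be^{ik\cdot X}u_k\,dk,\qquad D(u)=\frac1{|B|}\int_BQ_k(u_k)\,dk,\qquad Q_k(f):=\int_M|\nabla f+if\nabla(k\cdot X)|^2.$$

For $|k|\le\delta$, write $u_k=a(k)+v_k$, where $a(k)\in\mathbb C$ and $\int_Mv_k=0$. The Poincaré inequality on $M$ gives $Q_k(v_k)\ge c\|v_k\|^2_{L^2(M)}$. Since $X$ is harmonic, $\int_M\langle\nabla(k\cdot X),\nabla v_k\rangle=0$. Hence, by (2.4) and Young's inequality,
$$\begin{aligned}Q_k(u_k)&=\mu(M)|k|^2|a(k)|^2+Q_k(v_k)+2\operatorname{Re}\Big(\overline{a(k)}\int_M|\nabla(k\cdot X)|^2v_k\Big)\\&\ge(1-C\delta^2)\mu(M)|k|^2|a(k)|^2+\frac c2\|v_k\|^2_{L^2(M)}.\end{aligned}$$

For the remaining $k\in B$, put $a(k)=0$ and $v_k=u_k$. The lowest eigenvalue of $Q_k$ is continuous in $k$. It vanishes only if $e^{ik\cdot X}f$ is constant for some periodic $f\ne0$, which forces $k\in\Gamma^*$. Therefore $Q_k(u_k)\ge c_\delta\|v_k\|^2_{L^2(M)}$ for these $k$.

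Now define the real functions
$$F(y):=\frac1{|B|}\int_Ba(k)e^{ik\cdot y}dk,\qquad v:=u-F(X)=\frac1{|B|}\int_Be^{ik\cdot X}v_k\,dk.$$
By Parseval's and Plancherel's identities,
$$D(F(X))=\frac{\mu(M)}{|B|}\int_B|k|^2|a(k)|^2dk=\theta\int_{\mathbb R^n}|\nabla F|^2dy.$$
Integrating the lower bounds for $Q_k(u_k)$ over $B$, we obtain
$$D(u)\ge(1-C\delta^2)\,\theta\int_{\mathbb R^n}|\nabla F|^2dy+c_\delta\|v\|_2^2.$$
It follows that $\|v\|^2_{H^1(N)}\le C_\delta D(u)$. Moreover, Lemma 2.1(ii) and the Euclidean Sobolev inequality give
$$\int_N|F(X)|^{2^*}\le(1+C\delta)\big(D(u)/S_\infty\big)^{2^*/2}.\tag{3.2}$$

Distinguishing the cases $|v|\le\delta|u|$ and $|v|>\delta|u|$, we have pointwise
$$|u|^{2^*}\le(1-\delta)^{-2^*}|F(X)|^{2^*}+\delta^{-2}|u|^{2^*-2}v^2.$$
By Hölder's inequality on each cell and (2.2),
$$\int_N|u|^{2^*-2}v^2\le C\omega(u)^{2^*-2}\|v\|_{H^1(N)}^2.$$
Together with (3.2), this proves (3.1). Finally, $\omega(u)\le\|u\|_{2^*}$, so (3.1) bounds $D(u)$ from below when $\|u\|_{2^*}=1$. ∎

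The next proposition is the source of rigidity.

**Proposition 3.2.** *If $N$ is not Euclidean, then $S_N<S_\infty$.*

*Proof.* Let $u_\varepsilon:=\varepsilon^{(n-2)/2}U(\varepsilon X)$ and $I:=\theta S_n^{n/2}=S_\infty^{n/2}$. Since $2n-2\ge n+1$, Lemma 2.1(i) applies to $\partial_iU\partial_jU$ and to $U^{2^*}$. With (2.4), it gives
$$D(u_\varepsilon)=I+O(\varepsilon^3),\qquad\int_Nu_\varepsilon^{2^*}=I+O(\varepsilon^3).\tag{3.3}$$
Thus $u_\varepsilon$ realizes the value $S_\infty$ up to $O(\varepsilon^3)$. However, it is not a solution. Indeed, as $\Delta X=0$,
$$R_\varepsilon:=-\Delta u_\varepsilon-u_\varepsilon^{2^*-1}=-\varepsilon^{(n+2)/2}\sum_{i,j}(\sigma_{ij}-\delta_{ij})(\partial_{ij}U)(\varepsilon X).$$
We use this residual to gain a term of order $\varepsilon^2$.

By assumption, some $\psi:=\sigma_{kl}-\delta_{kl}$ is not identically zero. Then the symmetric matrix
$$b_{ij}:=|P|^{-1}\int_M\psi\,(\sigma_{ij}-\delta_{ij})$$
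is non-zero. Writing $U=f(|y|^2)$, we have
$$H:=\sum_{i,j} b_{ij}\partial_{ij}U=2f'\operatorname{tr}b+4f''\,by\cdot y.$$
Since $f'$ and $f''$ never vanish, $H\equiv0$ would give first $\operatorname{tr}b=0$ and then $b=0$. Hence we can choose $G\in C_c^\infty(\mathbb R^n)$ with $\int GH\,dy=1$.

Set $\varphi_\varepsilon:=\varepsilon^{n/2}\psi\,G(\varepsilon X)$. Its support has measure $O(\varepsilon^{-n})$. Using also Lemma 2.1(i), we find
$$D(\varphi_\varepsilon)\le C_0,\qquad\|\varphi_\varepsilon\|_{2^*}=O(\varepsilon),\qquad\int_NR_\varepsilon\varphi_\varepsilon=-\varepsilon+O(\varepsilon^3).$$
By Hölder's inequality, $\kappa_\varepsilon:=\int_Nu_\varepsilon^{2^*-1}\varphi_\varepsilon=O(\varepsilon)$.

Fix $t>0$ and let $u=u_\varepsilon+t\varepsilon\varphi_\varepsilon$. From (3.3), an integration by parts and the convexity of $|\cdot|^{2^*}$, we get
$$D(u)\le I+2t\varepsilon\kappa_\varepsilon-(2t-C_0t^2)\varepsilon^2+O(\varepsilon^3),\qquad\int_N|u|^{2^*}\ge I+2^*t\varepsilon\kappa_\varepsilon+O(\varepsilon^3).$$
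The terms containing $\kappa_\varepsilon$ cancel in the quotient, up to $O(\varepsilon^4)$. Taking $t=1/C_0$ gives
$$S_N\le S_\infty\Big(1-\frac{\varepsilon^2}{C_0I}\Big)+O(\varepsilon^3),$$
which is less than $S_\infty$ for small $\varepsilon$. ∎

Let $W\ge0$ be smooth and periodic. Put $Q(u):=D(u)+\int_NWu^2$, and let $S_Q\geq S_N>0$ be the infimum of $Q(u)/\|u\|_{2^*}^2$.

Fix smooth functions $\chi,\zeta\geq0$ on $\mathbb R^n$ with $\chi^2+\zeta^2=1$, such that $\chi=1$ for $|y|\le1$ and $\chi=0$ for $|y|\ge2$. For $\chi_R=\chi(X/R)$ and $\zeta_R=\zeta(X/R)$,
$$Q(\chi_Ru)+Q(\zeta_Ru)=Q(u)+\int_N\big(|\nabla\chi_R|^2+|\nabla\zeta_R|^2\big)u^2.\tag{3.4}$$

**Proposition 3.3.** *Assume that $S_Q<S_\infty$ or that $\min W>0$. Let $u_j\in\mathcal D$ satisfy $\|u_j\|_{2^*}\to1$ and $Q(u_j)\to S_Q$. Then, up to translations in $\Gamma$ and along a subsequence, for every $\eta>0$ there is a compact set $\Omega\subset N$ with*
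$$\limsup_j\int_{N\setminus\Omega}|u_j|^{2^*}\le\eta.\tag{3.5}$$

*Proof.* We have $\liminf_j\omega(u_j)>0$. This follows from (3.1) in the first case, and from (2.3) with $r=2$ in the second.

Translate so that $\|u_j\|_{L^{2^*}(\mathcal K)}\ge c>0$. Along a subsequence, $|u_j|^{2^*}\mu$ converges vaguely to a measure $\nu$ of total mass $\tau\in(0,1]$.

The set $A_R=\{R\le|X|\le2R\}$ is compact and $\mu(A_R)\le CR^n$. By Hölder's inequality, the last term in (3.4), evaluated at $u_j$, has upper limit at most $C\nu(A_R)^{2/2^*}$. This tends to zero as $R\to\infty$.

Apply the definition of $S_Q$ to $\chi_Ru_j$ and $\zeta_Ru_j$. Letting first $j\to\infty$ and then $R\to\infty$ in (3.4), we find
$$S_Q\ge S_Q\big(\tau^{2/2^*}+(1-\tau)^{2/2^*}\big).$$
Therefore $\tau=1$, which gives (3.5). ∎

*Proof of Theorem 1.4.* We use the manifold of Remark 2.1, with $W=(\lambda_0-\lambda)w^{2-2^*}$. By (2.1), $S_Q=S(\lambda)$.

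Take $v(x)=U(\varepsilon x)$ as a test function and let $\varepsilon\to0$. Denoting averages over a period by $\langle\cdot\rangle$, we get
$$S(\lambda_0)=S_N\le S_n\frac{\langle w^2\rangle}{\langle w^{2^*}\rangle^{2/2^*}}<S_n,\tag{3.6}$$
where the last inequality is strict because $w$ is not constant. Hence $N$ is not isometric to $\mathbb R^n$, and Proposition 3.2 gives $S_N<S_\infty$. Thus Proposition 3.3 applies for every $\lambda\le\lambda_0$.

Concentrating test functions show that $S(\lambda)\le S_n$, and equality holds for $\lambda\le\min V$. The function $S$ is non-increasing and upper semicontinuous. By (3.6), the set $\{\lambda\le\lambda_0:S(\lambda)<S_n\}$ is therefore an interval $(\lambda_*,\lambda_0]$ with $\min V\le\lambda_*<\lambda_0$. A ground state at some $\lambda<\lambda_*$ would give $S(\lambda')<S_n$ for $\lambda<\lambda'<\lambda_*$, so there is none.

Now let $\lambda\in(\lambda_*,\lambda_0]$. Take a minimizing sequence $v_j\ge0$ with $\|v_j\|_{2^*}=1$ that satisfies (3.5). We may assume that $v_j\to v$ weakly for $Q$, almost everywhere, and in $L^2_{loc}$. Put $z_j=v_j-v$ and $\tau=\int_Nv^{2^*}$. Then
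$$Q(v_j)=Q(v)+Q(z_j)+o(1),$$
and $\int_N|z_j|^{2^*}\to1-\tau$ by the Brezis–Lieb lemma [5].

For fixed $R$, since $z_j\to0$ in $L^2_{loc}$, identities (3.4) and (2.1) yield
$$Q(z_j)\ge\int_{\mathbb R^n}|\nabla(w\chi_Rz_j)|^2dx-o(1)\ge S_n\|\chi_Rz_j\|_{2^*}^2-o(1).$$
Letting $R\to\infty$ and using (3.5), we obtain
$$S(\lambda)\ge S(\lambda)\tau^{2/2^*}+S_n(1-\tau)^{2/2^*}.$$
Since $S(\lambda)<S_n$, this forces $\tau=1$. So $wv$ is a ground state. By elliptic regularity and the strong maximum principle, a multiple of it is a positive classical solution of (1.2). ∎

**Remark 3.1.** The inequality $S_N<S_n$, which excluded concentration above, can fail on a non-flat torus. Consider on $\mathbb R^3$ the metric
$$dx^2+e^{2f(x)}dy^2+e^{-2f(x)}dz^2,$$
with $f$ periodic and non-constant. Its scalar curvature is $-2f'^2$. Each plane $x=\text{const}$ is Euclidean, with area element $dy\,dz$. If $u^\#$ is the Schwarz symmetrization of $|u|$ in these planes, then $D(u)\ge\int_{\mathbb R^3}|\nabla u^\#|^2$. Hence $S_N\geq S_3$. For this reason, the next section uses only (3.5), which allows concentration.

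## 4. The subcritical regime $p\in(2,2^*)$

### 4.1 Preliminaries and compactness

When $\Gamma=\mathbb Z^n$ and $p<2^*$, the infimum of $D(u)/\|u\|_p^2$ is zero, because functions can spread out. We therefore penalize spreading, and show afterwards that the penalty is inactive.

Let $N$ be any periodic manifold with $S_N>0$, and let $\rho>0$ be smooth and periodic. Fix
$$2<p<2^*,\qquad q:=\frac{n(p-2)}2<p,\qquad1<r<q,\qquad m>0.$$
Let $\Psi(t)=1$ for $t\le1$ and $\Psi(t)=\frac12(t+t^{-1})$ for $t\ge1$. This function is $C^1$ and non-decreasing, and for $t\ge0$
$$\Psi(t)\ge\max\{1,t/2\},\qquad t\Psi'(t)\le\Psi(t),\qquad\Psi(\tau t)\ge\tau\Psi(t)\quad(0<\tau\le1).\tag{4.1}$$
We consider
$$J(u):=D(u)\,\Psi\Big(\frac{\|u\|_r^r}m\Big)^{2/n},\qquad\mathcal J:=\inf\Big\{J(u):u\in\mathcal D_r,\ \int_N\rho|u|^p=1\Big\}.$$

If $u$ is admissible, Hölder's and Sobolev's inequalities give
$$1\le\Big(\frac{\|\rho\|_\infty D(u)}{S_N}\Big)^{n/2}\int_N|u|^q.$$
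By (4.1), $D(u)^{n/2}\le2mJ(u)^{n/2}\|u\|_r^{-r}$. Interpolating $\int_N|u|^q$ between the exponents $r$ and $2^*$, we arrive at
$$\|u\|_r^r\le\Big[2m\Big(\frac{\|\rho\|_\infty J(u)}{S_N}\Big)^{n/2}\Big]^{1/\vartheta}\Big(\frac{J(u)}{S_N}\Big)^{2^*/2},\qquad\vartheta:=\frac{q-r}{2^*-r}.\tag{4.2}$$

**Proposition 4.1.** *The infimum $\mathcal J$ is attained by some $u\ge0$. Every non-negative minimizer has the following properties.*

*(i) If $\|u\|_r^r\le m$, a multiple of $u$ is a smooth positive solution of $-\Delta u=\rho u^{p-1}$.*

*(ii) If $r>\frac n{n-2}$, then $z:=u^{r/2^*}$ belongs to $\mathcal D$, and*
$$D(z)\le C_r\,\mathcal J\int_N\rho\,u^{p-2}z^2<\infty,\tag{4.3}$$
*where $C_r$ depends only on $r$ and $n$.*

*Proof.* Let $u_j\ge0$ be a minimizing sequence. By (4.2) it is bounded in $\mathcal D_r$. Also $\mathcal J>0$, since otherwise $u_j\to0$ in $\mathcal D_r$, hence in $L^p$.

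As $p>\max\{2,r\}$, inequality (2.3) allows us to translate $u_j$ so that $\|u_j\|_{L^p(\mathcal K)}\ge c>0$. Along a subsequence, $u_j\to u\neq0$ weakly in $\mathcal D_r$ and almost everywhere. Set $\tau=\int_N\rho u^p\in(0,1]$.

For any $v\in\mathcal D_r$ with $\int_N\rho|v|^p\le1$, normalizing $v$ and using the last property in (4.1) gives
$$J(v)\ge\mathcal J\Big(\int_N\rho|v|^p\Big)^\kappa,\qquad\kappa:=\frac{2+2r/n}p.$$
Here $\kappa<1$, because $r<q$. Weak convergence, the Brezis–Lieb lemma and the monotonicity of $\Psi$ yield
$$J(u_j)\ge J(u)+J(u_j-u)+o(1),\qquad\int_N\rho|u_j-u|^p\to1-\tau.$$
Hence $1\ge\tau^\kappa+(1-\tau)^\kappa$. It follows that $\tau=1$ and that $u$ is a minimizer.

Let $t=\|u\|_r^r/m$. The Euler–Lagrange equation, tested against functions in $\mathcal D_r$, reads
$$-\Delta u+\beta u^{r-1}=\alpha\rho u^{p-1},\qquad\beta=\frac{rD(u)\Psi'(t)}{nm\Psi(t)}\ge0.\tag{4.4}$$
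Testing with $u$ and using (4.1), we find $0<\alpha\le(1+r/n)D(u)\le3\mathcal J$. If $t\le1$, then $\beta=0$. Statement (i) then follows from elliptic regularity and the strong maximum principle.

For (ii), let $a=r/2^*\in(\frac12,1)$. The exponent $p-2+2a$ lies in $(r,2^*)$, so the integral in (4.3) is finite. For $\eta>0$, the function $(u^{2a-1}-\eta^{2a-1})_+$ is a Lipschitz function of $u$ that vanishes at zero. It therefore belongs to $\mathcal D_r$. Testing (4.4) with it and dropping the term with $\beta$, we get
$$\frac{2a-1}{a^2}\,D\big((u^a-\eta^a)_+\big)\le\alpha\int_N\rho\,u^{p-2+2a}.$$
Letting $\eta\to0$ proves (4.3). ∎

**Proposition 4.2.** *Let $\Gamma=\mathbb Z^n$ and let $N$ be non-Euclidean. Let $\rho_p$ be smooth positive periodic functions converging uniformly to $1$ as $p\to2^*$, and fix $r\in(\frac n{n-2},2^*)$. Then, for all $p<2^*$ close enough to $2^*$, the equation $-\Delta u=\rho_pu^{p-1}$ has a positive solution in $\mathcal D_r$.*

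*Proof.* For $p$ close to $2^*$ we have $r<q$. We apply Proposition 4.1 with $m=(2^*-p)^{-1}$. If the statement fails, there are $p_j\uparrow2^*$ and non-negative minimizers $u_j$ with
$$\|u_j\|_r^r>m_j\to\infty.\tag{4.5}$$

The penalty is eventually inactive on the normalized multiples of any fixed function in $C_c^\infty$. Hence
$$\limsup_jD(u_j)\le\limsup_j\mathcal J_j\le S_N.$$
Since $\vartheta_j\to1$, (4.2) gives $\|u_j\|_r^r\le Cm_j^2$. By our choice of $m_j$, it follows that $\|u_j\|_r^{2^*-p_j}\to1$.

Note that $2^*-q_j=\frac n2(2^*-p_j)$. Therefore, for $s_j=p_j$ or $s_j=q_j$ and for every measurable set $A$, interpolation yields
$$\int_Au_j^{s_j}\le(1+o(1))\Big(\int_Au_j^{2^*}\Big)^{\frac{s_j-r}{2^*-r}}.\tag{4.6}$$

Taking $A=N$ and $s_j=p_j$ shows that $\liminf_j\|u_j\|_{2^*}\ge1$. By the Sobolev inequality, $\|u_j\|_{2^*}\to1$ and $D(u_j)\to S_N$. Propositions 3.2 and 3.3 now apply with $W=0$. Since translates of minimizers are minimizers, we may assume (3.5).

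Given $\eta>0$, let $\Omega$ be as in (3.5). By (4.6), $\int_{N\setminus\Omega}u_j^{q_j}\le2\eta$ for large $j$. Let $z_j=u_j^{r/2^*}$. On $\Omega$ we use the bound $u_j^{p_j-2}z_j^2\le1+u_j^{2^*}$, and outside $\Omega$ we use Hölder's inequality. Then (4.3) becomes
$$D(z_j)\le C\big(\mu(\Omega)+1\big)+C\eta^{2/n}\|z_j\|_{2^*}^2\le C\big(\mu(\Omega)+1\big)+\frac{C\eta^{2/n}}{S_N}D(z_j),$$
with $C$ independent of $\eta$ and $j$.

For small $\eta$ the last term can be absorbed, so $D(z_j)$ is bounded. Then $\|u_j\|_r^r=\|z_j\|_{2^*}^{2^*}$ is bounded too, contradicting (4.5). ∎

### 4.2 Proof of Theorems 1.1 and 1.2

*Proof of Theorem 1.1.* If $M$ is flat, its universal cover $N$ is $\mathbb R^n$, and [14] applies. Suppose that $M$ is not flat, and let $\mu$ be the Riemannian volume. By Proposition A.1 there are two cases.

In the first case, $\pi_1(M)$ has a subgroup $\Gamma\cong\mathbb Z^n$ of finite index. Then $N$ is a non-Euclidean periodic manifold with group $\Gamma$. Proposition 4.2 with $\rho_p=1$ gives the claim.

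In the second case, $\|u\|_s\le C\|\nabla u\|_2$ for $r\le s\le2^*$, where $r=\frac{2(n+1)}{n-1}$. In particular $S_N>0$. Fix $p<2^*$ so close to $2^*$ that $r<q$, and take $\rho=1$. As $\mathcal J$ is non-increasing in $m$, the minimizers satisfy
$$\|u\|_r^r\le C\mathcal J^{r/2}\le C'$$
uniformly for $m\ge1$. For $m\ge\max\{1,C'\}$, Proposition 4.1(i) provides the solution. ∎

*Proof of Theorem 1.2.* By (3.6), the manifold of Remark 2.1 is not Euclidean. Apply Proposition 4.2 with $\rho_p=w^{p-2^*}$, and multiply the solution by $w$. For $n\ge5$ we have $\frac n{n-2}<2$, so we may take $r=2$. This gives a solution in $H^1(\mathbb R^n)$. ∎

**Remark 4.1.** Proposition 4.2 also covers
$$-\operatorname{div}(A\nabla u)=Ku^{p-1}\qquad\text{on }\mathbb R^n,$$
where the symmetric matrix $A>0$ and the function $K>0$ are smooth and periodic. It suffices to take $g=KA^{-1}$ and $\mu=K\,dx$. In the Euclidean case, $X$ transforms this equation into (1.1). Thus the Gidas–Spruck theorem holds exactly when the equation is the standard one written in other coordinates.

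### 4.3 Proof of Theorem 1.3

The second statement follows from the theorem of Grigor'yan and Sun [15]. If $p>2$ and the balls around a point of a complete manifold have volume $O(R^{2(p-1)/(p-2)})$, then $-\Delta u\ge u^{p-1}$ has no positive solution. The universal cover of a torus has volume growth $R^n$, so this applies for $2<p\le2_*$. For (1.2), use Remark 2.1 and the bound $w^{p-2^*}\ge c>0$.

Now fix $p_1\in(2_*,2^*)$, and choose $r$ with
$$\frac n{n-2}<r<\frac{n(p_1-2)}2.$$
Let $L\ge10$, $T>1$ and $\Gamma=L\mathbb Z^n$. Let $B_\gamma$ be the ball of radius $2$ centred at $\gamma\in\Gamma$, and let $\mathcal Q_\gamma$ be the cube of side $L$ with the same centre.

Choose a smooth $\Gamma$-periodic function $w$ with $1\le w\le T$. We require $w=T$ on the unit ball and $w=1$ outside $\bigcup_\gamma B_\gamma$. For $p\in[p_1,2^*)$ and $s\in\{p,2^*\}$, we solve
$$-\operatorname{div}(w^2\nabla u)=\rho u^{p-1},\qquad\rho:=(w/T)^s.\tag{4.7}$$

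For $s=2^*$, a multiple of $u$ solves (1.1) for the metric $w^{4/(n-2)}dx^2$. For $s=p$, a multiple of $wu$ solves (1.2) with $V=\Delta w/w$ and $\lambda=\lambda_0=0$. A dilation restores the period $1$.

We apply Proposition 4.1 with $g=w^{-2}dx^2$ and $\mu=dx$. Then $D(u)=\int w^2|\nabla u|^2dx$ and $S_N\ge S_n$. Below, $C$ depends only on $n$, $p_1$ and $r$, and any further dependence is displayed.

Take a cutoff equal to $1$ on $B_0$ and supported in the concentric ball of radius $3$. Since $w=1$ on the support of its gradient, it shows that $\mathcal J\le C$ for $m\ge C$. By (4.2), a minimizer $u$ satisfies
$$\int u^{2^*}\le C,\qquad\int u^q\le\int u^r+\int u^{2^*}\le C(m).$$

Let $z=u^{r/2^*}$. We split the integral in (4.3) into three parts.

*Outside the balls.* Here $\rho\le T^{-2}$. By Hölder's and Sobolev's inequalities, the contribution is at most $C(m)T^{-2}D(z)$.

*Balls on which $u$ is small.* Put $b_\gamma=(\int_{B_\gamma}u^q)^{2/n}$. The Sobolev–Poincaré inequality on $\mathcal Q_\gamma$ is scale invariant, and the mean of $z$ on $\mathcal Q_\gamma$ is at most $L^{-n/2^*}\|z\|_{L^{2^*}(\mathcal Q_\gamma)}$. Hence
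$$\int_{B_\gamma}u^{p-2}z^2\le b_\gamma\|z\|^2_{L^{2^*}(B_\gamma)}\le Cb_\gamma\Big(\|\nabla z\|^2_{L^2(\mathcal Q_\gamma)}+L^{2-n}\|z\|^2_{L^{2^*}(\mathcal Q_\gamma)}\Big).$$
We have $\sum_\gamma b_\gamma^{n/2}\le C(m)$. By Hölder's inequality, the balls with $b_\gamma\le\eta$ therefore contribute at most $\big(C\eta+C(m)L^{2-n}\big)D(z)$.

*The remaining balls.* Since $b_\gamma\le C(\int_{B_\gamma}u^{2^*})^{(p-2)/2^*}$, at most $C(\eta)$ balls have $b_\gamma>\eta$. Each contributes at most $\int_{B_\gamma}(1+u^{2^*})\le C$.

Altogether,
$$D(z)\le C(\eta)+\big[C\eta+C(m)(T^{-2}+L^{2-n})\big]D(z).$$
First fix $\eta$ with $C\eta\le\frac14$. Next fix a large $m\ge(2C(\eta)/S_n)^{2^*/2}$. Finally, choose $T$ and $L$ so that the bracket is at most $\frac12$. Then
$$\|u\|_r^r=\|z\|_{2^*}^{2^*}\le\big(D(z)/S_n\big)^{2^*/2}\le m.$$
Proposition 4.1(i) now gives a positive solution of (4.7). None of these choices depends on $p\in[p_1,2^*)$. ∎

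## A. Appendix

Let $\pi$ be a finitely generated group, and let $\mathsf v(R)$ be the number of its elements of word length at most $R$. We use the following results.

1. If $\liminf_{R\to\infty}\mathsf v(R)R^{-d}<\infty$ for some $d$, then $\pi$ has a nilpotent subgroup of finite index. This is Gromov's theorem [16], in the form given in [12].
2. Let $\pi$ be torsion-free and nilpotent, and let $h_i$ be the ranks of its lower central quotients. Then $\pi$ is the fundamental group of a closed aspherical manifold of dimension $\sum_ih_i$ [23]. Moreover, $\mathsf v(R)$ is comparable to $R^{\sum_iih_i}$ [4].
3. Suppose that $\mathsf v(R)\ge cR^d$ for all $R\geq1$, with $d>2$, and let $\Sigma$ be a finite symmetric generating set. Then every finitely supported $f$ satisfies [9, 10]
$$\|f\|^2_{\ell^{2d/(d-2)}}\le C\sum_{\gamma\in\pi}\sum_{s\in\Sigma}|f(\gamma s)-f(\gamma)|^2.$$

**Proposition A.1.** *Let $M$ be a closed aspherical Riemannian $n$-manifold, $n\geq3$, with universal cover $N$. Then at least one of the following holds:*

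*(a) $\pi_1(M)$ contains $\mathbb Z^n$ as a subgroup of finite index;*

*(b) $\|u\|_s\le C\|\nabla u\|_2$ for all $u\in C_c^\infty(N)$ and all $\frac{2(n+1)}{n-1}\le s\le2^*$.*

*Proof.* Suppose first that $\liminf\mathsf v(R)R^{-n-1}=0$. By the first result, $\pi_1(M)$ has a nilpotent subgroup $\Gamma$ of finite index. It is torsion-free because $M$ is aspherical.

Closed aspherical manifolds with the same fundamental group have the same dimension. The second result therefore gives $\sum_ih_i=n$ and $\sum_iih_i<n+1$. Thus $h_i=0$ for $i\ge2$. The commutator subgroup of $\Gamma$ is then finite, hence trivial, and (a) holds.

Otherwise $\mathsf v(R)\ge cR^{n+1}$ for all $R\ge1$. Let $f(\gamma)$ be the mean of $u$ on $\mathcal K_\gamma$. Choose a smooth bounded connected set $\mathcal K'$ containing $\mathcal K$ and its translates by the elements of $\Sigma$. The Poincaré inequality on $\gamma\mathcal K'$ bounds the difference between the values of $f$ at $\gamma$ and at any neighbour by $C\|\nabla u\|_{L^2(\gamma\mathcal K')}$.

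The third result, with $d=n+1$, then gives $\|f\|_{\ell^s}\le C\|\nabla u\|_2$ for $s\ge\frac{2(n+1)}{n-1}$. For $s\le2^*$ we also have
$$\|u\|_{L^s(\mathcal K_\gamma)}\le C\big(\|\nabla u\|_{L^2(\mathcal K_\gamma)}+|f(\gamma)|\big).$$
Taking the $\ell^s$ norm in $\gamma$ proves (b). ∎
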